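\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{\mathbin\lrcorner}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Pseudoholomorphic Curves and Cayley Submanifolds of Large Degree}
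\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $J$ be an almost complex structure on a closed $4$-manifold, compatible with an integral symplectic form. We first show that every large multiple of the symplectic class is dual to an embedded curve that is holomorphic for $J$ itself. The same argument gives closed embedded Cayley submanifolds of every large degree near suitable $6$-dimensional submanifolds of an $8$-manifold with a $\Spin(7)$-structure. We deduce that a fixed compact manifold with holonomy $\Spin(7)$ can contain embedded Cayley submanifolds of unbounded Euler characteristic. We also obtain compact Cayley submanifolds with boundary.
\end{abstract}

\section{Introduction}

A $\Spin(7)$-structure on an $8$-manifold is given by a $4$-form $\Phi$, and a Cayley submanifold is a $4$-dimensional submanifold on which $\Phi$ restricts to the volume form. These submanifolds go back to the work of Harvey and Lawson on calibrations \cite{HL82}. The Cayley condition is a determined elliptic equation of first order. So is the equation for $J$-holomorphic curves in an almost K\"ahler $4$-manifold, where the calibration is the symplectic form.

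McLean \cite{McL98} described the deformations of a closed Cayley submanifold. Ohst \cite{Ohs14} proved that they form a smooth moduli space for a generic $\Spin(7)$-structure, and studied the case with boundary. These results start from a given submanifold and allow the moduli spaces to be empty. The complementary problem is existence. Harvey and Lawson \cite[Section~6]{HL09} asked when a positive homology class has a multiple that is represented by a calibrated cycle. The usual constructions of closed Cayley submanifolds use symmetries, or perturb and glue given submanifolds \cite{Joy00}, \cite{Eng23}. The size of the permitted perturbation then depends on the submanifold.

For a closed $4$-manifold with an integral symplectic form $\sigma$ and a compatible $J$, the question is answered by Kodaira's embedding theorem if $J$ is integrable. For general $J$, Donaldson \cite{Don96} found symplectic surfaces dual to $k[\sigma]$. They are holomorphic for structures $J_k$ that tend to $J$ but depend on $k$. Taubes \cite{Tau00} found curves for $J$ itself in classes with non-zero Seiberg--Witten invariant. If $b^+>1$, this gives nothing in the class $k[\sigma]$ for large $k$, because symplectic $4$-manifolds have simple type.

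In this article, we correct Donaldson's hypersurfaces to exact solutions while keeping the ambient structure fixed. The difficulty is that the linearised operator has many small singular values, which come from slowly varying sections on the ambient space. We control them with Stokes' Theorem, a Lefschetz theorem at bounded scale, and the compactness method of Avellaneda and Lin \cite{AL87} from homogenisation theory.

We fix notation in Section~\ref{sec:prelim} and study Donaldson's hypersurfaces in Section~\ref{sec:don}. The deformation map is defined in Section~\ref{sec:map}. In Section~\ref{sec:solve} we invert its linearisation and prove the next two theorems.

\begin{theorem}\label{thm:A}
Let $Z$ be a closed, connected $4$-manifold with an almost complex structure $J$ and a compatible symplectic form $\sigma$ with integral class. Let $\cH$ be the space of closed $J$-anti-invariant $2$-forms.

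Then for every sufficiently large $k$ there is a connected embedded $J$-holomorphic curve $X_k$ dual to $k[\sigma]$, and $k^{-1}X_k\to\sigma$ as currents. The moduli space of $J$-holomorphic curves near $X_k$ is a smooth manifold of dimension $k^2[\sigma]^2+k\,c_1(Z)\cdot[\sigma]+\dim\cH$. If $\cH=0$, then $X_k$ is regular.
\end{theorem}

A $6$-dimensional submanifold of a manifold with a $\Spin(7)$-structure inherits an almost complex structure once its normal bundle is oriented. We call a closed positive $(1,1)$-form with integral class a \emph{polarisation}. For the term \emph{unobstructed}, see Definition~\ref{def:unob}.

\begin{theorem}\label{thm:B}
Let $M$ be an $8$-manifold with a $\Spin(7)$-structure, possibly with torsion. Let $Z\subseteq M$ be a closed, connected $6$-dimensional submanifold with a polarisation $\sigma$, and suppose that $(Z,\sigma)$ is unobstructed.

Then for every sufficiently large $k$ there is a closed, connected, embedded Cayley submanifold $X_k$ of $M$ which is isotopic to a symplectic submanifold of $Z$ dual to $k[\sigma]$. Its deformation operator is surjective, and $\chi(X_k)=k^3\int_Z\sigma^3+O(k^2)$.
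\end{theorem}

Section~\ref{sec:ex} contains examples. There we show that the hypothesis of Theorem~\ref{thm:B} is stable under perturbation, and we deduce the following two corollaries.

\begin{corollary}\label{cor:hol}
There is a compact Riemannian $8$-manifold with holonomy $\Spin(7)$ that contains closed, connected, embedded Cayley submanifolds with surjective deformation operator and arbitrarily large Euler characteristic.
\end{corollary}

\begin{corollary}\label{cor:bdy}
Let $N$ be a $7$-manifold with a torsion-free $G_2$-structure. Let $(C_t)$ be a family of closed, connected coassociative submanifolds whose derivative at $t=0$ corresponds to a nowhere vanishing self-dual $2$-form $\sigma$ on $C_0$. Suppose that no non-zero closed self-dual $2$-form is pointwise orthogonal to $\sigma$.

Then for infinitely many $g$, and for all $t>0$ that are small depending on $g$, there is a Cayley submanifold of $S^1\times N$ diffeomorphic to $S^1\times[0,1]\times\Sigma_g$ with boundary on $S^1\times(C_0\cup C_t)$ and meeting it orthogonally.
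\end{corollary}

\begin{remarks}\mbox{}
\begin{enumerate}
\item[(i)] Theorem~\ref{thm:A} makes no genericity assumption on $J$ and no assumption on $b^+$. Integrality cannot simply be dropped, as there are K\"ahler tori without curves. It can be arranged if $\cH=0$ (Lemma~\ref{lem:rational}).
\item[(ii)] We do not prove that every compact manifold with holonomy $\Spin(7)$ contains a polarised submanifold, or an embedded Cayley submanifold.
\end{enumerate}
\end{remarks}

\section{Preliminaries}\label{sec:prelim}

In this section we put both theorems into one framework. We have a Riemannian manifold $M$ and a closed submanifold $Z$ of dimension $n=2m$, with an orthogonal almost complex structure $J$, Hermitian form $\omega$ and polarisation $\sigma$. We also have a Euclidean vector bundle $\cE\to M$ with a metric connection, a subbundle $\cE_0\subseteq\cE|_Z$, and an $\cE$-valued $(n-2)$-form $\tau$. We write $\alpha_\xi=\ip{\tau,\xi}$ for $\xi\in\cE$. The equation to be solved is $\tau|_X=0$. Signs written $\pm$ are universal and will not matter.

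\paragraph{Case A.} Here $M=Z$, $m=2$ and $\Phi=\omega=\sigma$. The bundle $\cE=\cE_0$ consists of the anti-invariant $2$-forms, and $\alpha_\xi=\xi$. For each $2$-plane $P$ we put $E_P=\cE$.

\paragraph{Case B.} Here $m=3$, $\cE=\Lambda^2_7M$, and $\tau$ is the $4$-fold cross product, so that
\[
\alpha_{v\times w}=w^\flat\wedge(v\hk\Phi)-v^\flat\wedge(w\hk\Phi).
\]
For each $4$-plane $P$ close to a Cayley plane there is a $4$-dimensional subspace $E_P\subseteq\cE$ that depends smoothly on $P$ and contains $\tau(P)$. If $P$ is Cayley, then $E_P=P\times n_1$ for any unit normal $n_1$, and $P^\perp\times P^\perp$ is orthogonal to $E_P$. See \cite[Section~2 and the proof of Proposition~3.3]{Ohs14}.

Let $(n_1,n_2)$ be a positive orthonormal normal frame of $Z$. Then $Jv=n_1\times n_2\times v$. In a $\Spin(7)$-frame one sees that $\Phi|_Z=\pm\frac12\omega^2$, that $(n_2\hk n_1\hk\Phi)|_Z=\pm\omega$, and that $\rho=(n_1\hk\Phi)|_Z$ is the real part of a non-zero $(3,0)$-form. So complex $2$-planes in $TZ$ are Cayley. Let $\cE_0=TZ\times n_1$, the orthogonal complement of $n_1\times n_2$. Then $\alpha_{n_1\times n_2}|_Z=0$, and for $\xi=w\times n_1$ we have
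\begin{equation}\label{eq:alpha}
\alpha_\xi|_Z=-w^\flat\wedge\rho,\quad (n_1\hk\alpha_\xi)|_Z=\pm(Jw)^\flat\wedge\omega,\quad (n_2\hk\alpha_\xi)|_Z=\pm w^\flat\wedge\omega .
\end{equation}

\medskip
In both cases $\alpha_\xi|_Z$ has type $(m,m-2)+(m-2,m)$, so $\sigma\wedge\tau|_Z=0$. A complex hyperplane $P\subseteq TZ$ is calibrated by $\pm\Phi$. We change the sign of $\Phi$ if necessary, so that
\begin{equation}\label{eq:cousin}
\bigl(u\hk(v^\flat\wedge\Phi)\bigr)(P)=\ip{u^\perp,v^\perp}\qquad\text{for }u,v\in TM,
\end{equation}
where $\perp$ is the projection onto $P^\perp$.

Define a first-order operator $\cL^*\colon\Gamma(\cE_0)\to\Gamma(TM|_Z)$ by
\[
\ip{v,\cL^*\xi}\vol_Z=\sigma\wedge(v\hk d\alpha_\xi)|_Z .
\]
This does not depend on how $\xi$ is extended off $Z$, since $\sigma\wedge\tau|_Z=0$. The formal adjoint $\cL$ is the linearisation of $v\mapsto\sigma\wedge\exp_v^*\tau$.

The symbol of $\cL^*$ at a covector $\zeta\ne0$ is injective. In Case~A this holds because non-zero anti-invariant forms are non-degenerate. In Case~B, let $w\times n_1$ be in the kernel. Taking $v$ tangent to $Z$ gives $\zeta\wedge w^\flat\wedge\rho=0$, so $w^\flat$ lies in the span of $\zeta$ and $J\zeta$. Taking $v=n_1,n_2$ then gives $w=0$, as $\zeta\wedge J\zeta\wedge\omega\wedge\sigma\ne0$. So $\cH=\ker\cL^*$ has finite dimension. In Case~A it is the space in Theorem~\ref{thm:A}.

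\begin{definition}\label{def:unob}
In Case~B, the pair $(Z,\sigma)$ is \emph{unobstructed} if $\cH=0$.
\end{definition}

We assume this in Case~B until the end of Section~\ref{sec:solve}.

By a \emph{flat model} we mean that $M$ is Euclidean, $\tau$ is constant, $Z=\C^m$, and $S\subseteq Z$ is a piece of a complex hypersurface. Let $\nu$ be the normal bundle of $S$ in $M$, let $E=E_{TS}$, and let $\pi\colon\cE\to E$ be the orthogonal projection. The linearisation $D\colon\Gamma(\nu)\to\Gamma(E)$ of $\tau|_S$ satisfies $\int\ip{DV,\xi}=\int V\hk d\alpha_\xi$ for compactly supported $V$.

In Case~A, it follows that $D^*$ is the operator $\bar\partial$ on complex functions. In Case~B, we use $n_1$ to identify $\cE_0$ with $T^*Z$ and $E$ with $T^*S$, so that $\pi$ restricts $1$-forms to $S$. By \eqref{eq:alpha}, up to constant factors,
\begin{equation}\label{eq:model}
D^*\psi=\bigl((d\psi)^{2,0},\ d(J\psi)\wedge\omega,\ d\psi\wedge\omega\bigr),
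\end{equation}
where the last two entries are the components along $n_1$ and $n_2$. This operator is equivalent to $d^+\oplus d^*$. We will use the following facts about flat models.
\begin{enumerate}
\item[(M1)] $D$ is elliptic. If $v\in TM$ and $c\in\cE_0$ are constant, then $D(v^\perp)=0$ and $D^*(\pi c)=0$.
\item[(M2)] In Case~B, $|d^+\psi|+|d^+(J\psi)|\le C|D^*\psi|$.
\item[(M3)] In Case~B, $|\Delta\ip{V,n_i}|\le C|\nabla DV|$. Indeed, $D^*df$ and $D^*(J\,df)$ are non-zero constant multiples of $(\Delta f)n_1$ and $(\Delta f)n_2$, and we take adjoints.
\end{enumerate}

\section{Donaldson Hypersurfaces}\label{sec:don}

In this section we recall Donaldson's theorem. Then we show that his hypersurfaces are connected at a bounded scale, and simply connected at a bounded scale if $m=3$. We use this to extend functions and $1$-forms to $Z$.

\subsection{Rescaling}

Let $\eps=k^{-1/2}$. Multiply the metric by $k$, rescale $\Phi$ and $\tau$ accordingly, and write $\sigma$ for $k\sigma$. Then the $j$-th derivatives of the ambient tensors are $O(\eps^j)$, and $\vol(Z)$ is of order $\eps^{-n}$. We always take $k$ large. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $k$. Balls $B_R=B(z,R)$ are taken in $Z$. A section is \emph{constant at $z$} if it is parallel along the geodesics of $Z$ issuing from $z$.

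Choose a Hermitian line bundle with a connection whose curvature is $-2\pi i$ times the original form $\sigma$.

\begin{theorem}[{\cite{Don96}; see \cite[Theorem~1.1]{Aur01} for all derivatives}]
There are constants $c_0>0$ and $C_j$ such that, for large $k$, the $k$-th power of this bundle has a section $s$ with $|\nabla^js|\le C_j$ and $|\nabla^j\bar\partial s|\le C_j\eps$ for all $j\ge0$, and with $|\partial s|\ge c_0$ wherever $|s|\le c_0$.
\end{theorem}

Let $S=s^{-1}(0)$. It has bounded geometry, a tubular neighbourhood of fixed radius in $M$, and $\vol(S\cap B_R)\lesssim R^n$ for $R\ge1$. On a ball of fixed radius, solving a $\bar\partial$-equation changes $s$ by $O(\eps)$ into a holomorphic section over $\C^m$. So \emph{on each such ball, $(M,\tau,Z,S)$ is $O(\eps)$-close in every $C^j$ to a flat model}. In particular, (M1)--(M3) hold up to differential operators with coefficients $O(\eps)$.

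We write $\|\cdot\|$ for $L^2$-norms. For a tensor $h$ on $Z$ or on $S$, let $h^\sharp(z)$ be the supremum of $|h|$ over $B(z,1)$, and let $\|h\|_\sharp=\|h^\sharp\|_{L^2(Z)}$. Then $\|h\|_{L^2(S)}\lesssim\|h\|_\sharp$. Replacing $1$ by another fixed radius changes integrals of powers of $h^\sharp$ by at most a constant factor.

The Poincar\'e--Lelong formula says that
\begin{equation}\label{eq:PL}
\int_S\beta=\int_Z\sigma\wedge\beta+\int_Z\vartheta\wedge d\beta
\end{equation}
for every $(n-2)$-form $\beta$, where
\[
\vartheta=\pm\frac1{2\pi}\operatorname{Im}\frac{\nabla s}{s}=\pm\frac1{2\pi}\,d\log|s|\circ J+O(\eps/|s|).
\]
Transversality gives $|s|\gtrsim\min\{1,\operatorname{dist}(\cdot,S)\}$. So $1/|s|$ has bounded integral over unit balls, and the last term of \eqref{eq:PL} is $O(\int_Z(d\beta)^\sharp)$.

\subsection{A Lefschetz Theorem at Bounded Scale}

\begin{lemma}\label{lem:top}
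There is $\ell_0$ such that $S$ meets every ball of radius $\ell_0$. Furthermore, for every $\ell$ there is $\ell'$ such that for large $k$:
\begin{enumerate}
\item[(i)] two points of $S$ at distance at most $\ell$ in $Z$ are joined by a path in $S$ of length at most $\ell'$, and
\item[(ii)] if $m=3$, every loop in $S$ of length at most $\ell$ bounds a disc in $S$ of area and diameter at most $\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence $k\to\infty$ with base points in $Z$. In normal coordinates and radial gauge, a subsequence of the sections converges in $C^\infty_{\mathrm{loc}}$ to a bounded holomorphic section $s_\infty$ over $\C^m$ of a line bundle with constant positive curvature. The limit satisfies the same transversality bound, so the hypersurfaces converge smoothly to $S_\infty=s_\infty^{-1}(0)$. Arguing by contradiction, it suffices to show that $S_\infty$ is non-empty and connected, and simply connected if $m=3$.

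We follow the Morse-theoretic proof of the Lefschetz theorem \cite{Bot59}. Let $A=\{|s_\infty|\ge c_0/2\}$, and consider
\[
f=\log|s_\infty|+\delta(1+|z|^2)^{1/2}
\]
on $A$. This function is proper and bounded below. For small $\delta>0$, its complex Hessian is negative definite and its gradient points into $A$ along $\partial A$. After a small perturbation it is a Morse function, and each critical point has index at least $m$. So $(A,\partial A)$ is $(m-1)$-connected, and hence so is $(\C^m,\{|s_\infty|\le c_0/2\})$.

By transversality, there is a vector field $Y$ on $\{|s_\infty|\le c_0/2\}$ with $\nabla_Ys_\infty=-s_\infty$ and $|Y|\lesssim|s_\infty|$. Its flow deformation retracts this set onto $S_\infty$. So $(\C^m,S_\infty)$ is $(m-1)$-connected, as required.
\end{proof}

\begin{lemma}\label{lem:ext}\mbox{}
\begin{enumerate}
\item[(i)] For every function $u$ on $S$ there is a function $U$ on $Z$ with
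\[
\|u-U|_S\|+\|dU\|_\sharp\lesssim\|du\|,\qquad\|U\|_\sharp\lesssim\|u\|.
\]
\item[(ii)] If $m=3$, then for every $1$-form $\theta$ on $S$ there are a $1$-form $\xi$ on $Z$ and a function $w$ on $S$ with
\[
\|\theta-\xi|_S-dw\|+\|d\xi\|_\sharp+\|\nabla d\xi\|_\sharp\lesssim\|d\theta\|,\qquad\|\xi\|_\sharp\lesssim\|\theta\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the heat operator $e^{-\Delta}$, which commutes with $d$. By the Spectral Theorem, this changes $u$ by a function of norm at most $\|du\|$. It changes $\theta$ by an exact form plus a form of norm at most $\|d\theta\|$. Local elliptic estimates give $\|e^{-\Delta}h\|_\sharp\lesssim\|h\|$. So it is enough to prove the inequalities with $\|\cdot\|_\sharp$ on the right.

Fix $\delta>0$ much smaller than the injectivity radius and the normal injectivity radius of $S$. Take a maximal $\delta$-separated set $\{z_i\}\subseteq Z$ and a partition of unity $\chi_i$ with bounded derivatives and supports in $B(z_i,2\delta)$. Let $p_i\in S$ be a nearest point to $z_i$. By Lemma~\ref{lem:top}, the function $U=\sum u(p_i)\chi_i$ satisfies (i).

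For (ii), whenever the supports of $\chi_i$ and $\chi_j$ meet, join $p_i$ to $p_j$ by a path $\gamma_{ij}$ in $S$ of bounded length, with $\gamma_{ji}$ its reverse. Use the short geodesic if both supports meet $S$. Put $c_{ij}=\int_{\gamma_{ij}}\theta$ and $\xi=\sum c_{ij}\chi_i\,d\chi_j$. Since $\sum d\chi_j=0$,
\[
d\xi=\sum_{i,j,l}(c_{ij}+c_{jl}+c_{li})\,\chi_l\,d\chi_i\wedge d\chi_j .
\]
Each bracket is the integral of $d\theta$ over a disc of bounded size, by Lemma~\ref{lem:top}. This gives the bounds on $\xi$.

If the support of $\chi_i$ meets $S$, let $w_i$ be the integral of $\theta$ along the short geodesics from $p_i$. Then $dw_i=\theta$ and $w_i-w_j=c_{ij}$, up to errors bounded by a local supremum of $|d\theta|$. So $w=\sum\chi_iw_i$ satisfies
\[
dw=\sum\chi_i\,dw_i+\sum(w_j-w_i)\chi_i\,d\chi_j=\theta-\xi|_S
\]
up to errors of the same kind.
\end{proof}

\section{The Deformation Map}\label{sec:map}

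In this section we define the map whose zeros we seek. We arrange that its pairing with sections of $\cE_0$ is governed by Stokes' Theorem.

Let $\nu$, $E$ and $\pi$ be defined for $S$ as in the flat model, and put $\pi^\perp=1-\pi$. For a $C^1$-small section $V$ of $\nu$, define $T(V)\in\Gamma(\cE|_S)$ by $T(V)\vol_S=\exp_V^*\tau$, using parallel transport along the geodesics $r\mapsto\exp(rV)$. Then $T(V)$ is pointwise a uniformly smooth function of $(V,\nabla V)$, and $T(0)=O(\eps)$ in every $C^j$. Since $\tau(P)\in E_P$,
\begin{equation}\label{eq:perp}
\pi^\perp T(V)=A(V,\nabla V)\,\pi T(V),
\end{equation}
where $A$ is uniformly smooth and $A(0,0)=0$. The operator $D=\pi\,dT_0$ is locally $O(\eps)$-close to that of a flat model.

For $\xi\in\Gamma(\cE_0)$ and a large fixed $r_0$, put
\[
[\xi](z)=\sup_{B(z,r_0)}\bigl(\eps|\xi|+|\nabla\xi|+|\nabla^2\xi|+|\nabla^3\xi|\bigr).
\]
We extend $\xi$ off $Z$ by parallel transport along normal geodesics. For $e\in\Gamma(E)$, define
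\[
\|e\|_\cD=\|e\|_{C^{1,1/2}}+\sup_{\xi\ne0}\frac{|\int_S\ip{e,\xi}|}{\int_Z[\xi]} .
\]

In Case~B, discarding $\pi^\perp T$ would change the pairing with $\xi$ too much. So we move this component into $E$. There is a fixed $R_1$ such that $\int_{S\cap B(z,R_1)}|\pi c|^2\gtrsim|c|^2$ for all $c\in\cE_0$ constant at $z$. Otherwise some limit $S_\infty$ has a non-zero constant normal vector in $\C^3$. Being connected, it then lies in a real hyperplane, although it meets every ball of radius $\ell_0+1$.

Take a partition of unity $\chi_i$ on $Z$ with bounded derivatives, overlaps and supports, such that $\chi_i\gtrsim1$ on a ball $B(z_i,R_1)$. For $x\in\Gamma(\cE|_S)$, let $c_i$ be the section of $\cE_0$ that is constant at $z_i$ and satisfies $\int_S\chi_i\ip{\pi c_i-x,c}=0$ for all such sections $c$. Put $Kx=\sum\chi_i\pi c_i$. The operator $K$ has a smooth kernel with bounded derivatives, supported within bounded distance of the diagonal. Subtracting from $\xi$ its constant approximation at $z_i$ in the $i$-th summand shows that
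\begin{equation}\label{eq:K}
\int_S\ip{Kx-x,\xi}=\int_S\ip{x,y_\xi}\quad\text{with}\quad|y_\xi|\lesssim[\xi].
\end{equation}
In Case~A we have $\pi^\perp=0$, and we put $K=0$ and $y_\xi=0$. Now define
\[
F(V)=\pi T(V)+K\pi^\perp T(V),\qquad L=dF_0,\qquad Q(V)=F(V)-F(0)-LV .
\]
If $V$ is $C^1$-small and $F(V)=0$, then $T(V)=0$, by \eqref{eq:perp} and the supremum norm bound for $K$. Also by \eqref{eq:perp}, $L=D+\cK$, where $\cK$ has a smooth kernel that is $O(\eps)$ in every $C^j$ and is supported within bounded distance of the diagonal.

\begin{lemma}\label{lem:map}
We have $\|F(0)\|_\cD\lesssim\eps$. For $V,V'$ small in $C^{2,1/2}$,
\begin{equation}\label{eq:quad}
\|Q(V)-Q(V')\|_\cD\lesssim\bigl(\|V\|_{C^{2,1/2}}+\|V'\|_{C^{2,1/2}}\bigr)\|V-V'\|_{C^{2,1/2}} .
\end{equation}
For all $V$ and $\xi$,
\begin{equation}\label{eq:lin}
\int_S\ip{LV,\xi}=\int_SV\hk d\alpha_\xi+O(\eps)\int_S[\xi]\,(|V|+|\nabla V|).
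\end{equation}
\end{lemma}

\begin{proof}
The H\"older estimates are clear, so we consider the pairings with $\xi$. Let $\delta\xi(V)$ be the difference between $\xi\circ\exp_V$, transported back to $S$, and $\xi$. Then $\ip{T(V),\xi+\delta\xi(V)}\vol_S=\exp_V^*\alpha_\xi$. The homotopy formula and \eqref{eq:K} give
\begin{align*}
\int_S\ip{F(V),\xi}={}&\int_S\alpha_\xi+\int_S\int_0^1\exp_{rV}^*\bigl(\partial_r\exp_{rV}\hk d\alpha_\xi\bigr)\,dr\\
&-\int_S\ip{T(V),\delta\xi(V)}+\int_S\ip{\pi^\perp T(V),y_\xi}.
\end{align*}
The last three integrands are pointwise functions of $(V,\nabla V)$. They vanish at $0$, and their first two derivatives are $O([\xi])$. This proves \eqref{eq:quad}. Their linear parts give \eqref{eq:lin}, because $T(0)$ and $\pi^\perp dT_0$ are $O(\eps)$.

It remains to show that $|\int_S\alpha_\xi|\lesssim\eps\int_Z[\xi]$. Write $\alpha_\xi|_Z=\operatorname{Re}\beta$ with $\beta$ of type $(m,m-2)$, and put $u=\log|s|$. As $\sigma\wedge\beta=0$, formula \eqref{eq:PL} reduces the problem to estimating $\int_Z(du\circ J)\wedge d\beta$. We have $d\beta=\bar\partial\beta+N\beta$, where $N\beta$ has type $(m-1,m)$ and $N$ is a tensor with $|N|\lesssim\eps$ and $|\nabla N|\lesssim\eps^2$. Comparing types,
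\[
\int_Z(du\circ J)\wedge d\beta=-i\int_Zdu\wedge d\beta+2i\int_Zdu\wedge N\beta=-2i\int_Zu\,d(N\beta).
\]
This is $O(\eps)\int_Z[\xi]$, since $u$ has bounded $L^1$-norm on unit balls.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $1\le R\lesssim\eps^{-1}$, and let $v\in\Gamma(TM|_Z)$ be supported in $B_R$ with $|\nabla^jv|\le C_jR^{-j}$. Then $L(v^\perp)=O(R^{-1})$, and
\[
\int_S\ip{L(v^\perp),\xi}=\int_Z\ip{v,\cL^*\xi}+O(R^{-1})\int_{B_{R+C}}\bigl([\xi]+R^{-1}|\xi|\bigr).
\]
\end{lemma}

\begin{proof}
The first claim follows from (M1). Extend $v$ off $Z$ by parallel transport. By \eqref{eq:lin} and Cartan's formula, the left-hand side equals the integral over $S$ of the Lie derivative of $\alpha_\xi$ along $v$, up to an admissible error. This Lie derivative is $\alpha_{\nabla_v\xi}+\ip{\tau_v,\xi}$, where $\tau_v=O(R^{-1})$ and $\nabla\tau_v=O(R^{-2})$. The first term is $O(\eps)[\xi]$ on $S$, and its product with $\sigma$ vanishes on $Z$. Applying \eqref{eq:PL} to the second term gives the result.
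\end{proof}

\section{Solving the Equation}\label{sec:solve}

We first show in Section~\ref{sec:rig} that sections on which $L^*$ is small are close to slowly varying sections on $Z$. This gives a right inverse of $L$ with $L^2$-bounds in Section~\ref{sec:L2}, which we improve to pointwise bounds in Section~\ref{sec:pt}. The main theorems follow in Section~\ref{sec:proof}.

\subsection{Approximation by Ambient Sections}\label{sec:rig}

For $\psi\in\Gamma(E)$, put $\cN(\psi)=\|L^*\psi\|+\eps\|\psi\|$.

\begin{proposition}\label{prop:korn}
For every $\psi$ there is $\xi\in\Gamma(\cE_0)$ with
\[
\|\psi-\pi\xi\|+\bigl\|[\xi]\bigr\|_{L^2(Z)}\lesssim\cN(\psi).
\]
If $\psi$ is supported in $B_R$ with $R\ge1$, then $\xi$ can be chosen with support in $B_{2R}$, and
\begin{equation}\label{eq:dual}
\Bigl|\int_S\ip{e,\psi}\Bigr|\lesssim R^m\|e\|_\cD\,\cN(\psi)\qquad\text{for all }e.
\end{equation}
\end{proposition}

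\begin{proof}
Write $\cN=\cN(\psi)$. By ellipticity, $\|D^*\psi\|+\eps\|\nabla\psi\|\lesssim\cN$. So all errors in the comparison with the flat model are $O(\cN)$ in $L^2$.

It suffices to find $\xi$ with $\|\psi-\pi\xi\|+\|\nabla\xi\|_\sharp+\eps\|\xi\|_\sharp\lesssim\cN$. The higher derivatives are then controlled after replacing $\xi$ by a partition-of-unity combination of its constant approximations. Cut-off functions that do not depend on $k$ have derivatives $O(\eps)$. Using these on $\psi$ and afterwards on $\xi$, we may assume that $\psi$ is a complex function in Case~A and a real $1$-form in Case~B.

In Case~A, Stokes' Theorem gives $\|\partial\psi\|=\|\bar\partial\psi\|$. So $\|d\psi\|\lesssim\cN$, and Lemma~\ref{lem:ext}(i) applies.

In Case~B, give $S$ the orthogonal almost complex structure nearest to $J$, and let $\theta=\psi^{0,1}$. On a closed $4$-manifold $\|d\theta\|^2=2\|d^+\theta\|^2$, so $\|d\theta\|\lesssim\cN$ by (M2). Lemma~\ref{lem:ext}(ii) gives
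\[
\theta=\xi|_S+dw+\zeta,\qquad\|\zeta\|+\|d\xi\|_\sharp+\|\nabla d\xi\|_\sharp+\eps\|\xi\|\lesssim\cN,
\]
with $\xi$ and $w$ complex. We may add an exact form $dW$ to $\xi$ and subtract $W|_S$ from $w$. The map $W\mapsto d(\partial W\wedge\sigma^2)$ is a multiple of the Laplacian of the metric $\sigma(\cdot,J\cdot)$. So we can arrange that
\begin{equation}\label{eq:gauge}
d(\xi^{1,0}\wedge\sigma^2)=0,
\end{equation}
while changing $\|\xi\|$ by at most a constant factor. Together with $d\xi$, the left-hand side of \eqref{eq:gauge} is an operator with injective symbol. The elliptic estimate on $Z$, rescaled, gives $\|\nabla\xi\|\lesssim\|d\xi\|+\eps\|\xi\|$. Interior estimates for $\xi$ minus a constant then give $\|\nabla\xi\|_\sharp+\eps\|\xi\|_\sharp\lesssim\cN$.

We claim that $\|dw\|\lesssim\cN$. Then $2\operatorname{Re}\xi$ is the required section. Since $\int_Sdw\wedge d\bar w\wedge\sigma=0$, and $\sigma|_S$ is a positive $(1,1)$-form up to $O(\eps)$,
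\[
\|dw\|^2\lesssim\Bigl|\int_S\partial w\wedge d\bar w\wedge\sigma\Bigr| .
\]
As $\theta^{1,0}=0$, we have $\|\partial w+\xi^{1,0}|_S\|\lesssim\cN$. Put $\beta=d(\xi^{1,0}\wedge\sigma)$, so that $\|\beta\|_\sharp\lesssim\cN$. Let $U$ be the extension of $\bar w$ from Lemma~\ref{lem:ext}(i). Integration by parts gives
\[
\|dw\|^2\lesssim\Bigl|\int_S\bar w\beta\Bigr|+\cN\|dw\|\lesssim\Bigl|\int_SU\beta\Bigr|+\cN\|dw\|.
\]
Now $d\beta=0$, and $\sigma\wedge\beta=0$ by \eqref{eq:gauge}. So \eqref{eq:PL} gives $|\int_SU\beta|\lesssim\|dU\|_\sharp\|\beta\|_\sharp\lesssim\cN\|dw\|$. This proves the claim.

Finally, let $\psi$ be supported in $B_R$. The Sobolev inequality on $Z$, rescaled, and H\"older's inequality give $\|\xi\|_{L^2(B_{3R})}\lesssim R(\|\nabla\xi\|+\eps\|\xi\|)$. So we may multiply $\xi$ by a cut-off function that equals $1$ on $B_R$ and is supported in $B_{2R}$. Writing $\psi=(\psi-\pi\xi)+\pi\xi$ and using the Cauchy--Schwarz inequality yields \eqref{eq:dual}.
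\end{proof}

\subsection{Integral Estimates}\label{sec:L2}

We regard elements of $\cH$ as sections of $E$ by restriction; recall that $\cH=0$ in Case~B. By \eqref{eq:PL}, $\|h\|_{L^2(S)}$ is comparable to $\eps^{-m}\sup_Z|h|$ for $h\in\cH$.

\begin{proposition}\label{prop:L2}
There is a linear map $e\mapsto(\psi,h)$ with $h\in\cH$ and
\[
LL^*\psi=e+h,\qquad\cN(\psi)\lesssim\eps^{-m}\|e\|_\cD,\qquad\|h\|_\cD\lesssim\|e\|_\cD .
\]
\end{proposition}

\begin{proof}
We first show that $\eps\|\psi\|\lesssim\|L^*\psi\|$ for $\psi$ orthogonal to $\cH$. If not, there is a sequence with $k\to\infty$, $\|\psi\|=\eps^{-m}$ and $\|L^*\psi\|=o(\eps^{1-m})$. Let $\xi_k$ be given by Proposition~\ref{prop:korn}. In the original metric, the $\xi_k$ are bounded in $H^1(Z)$ and bounded away from $0$ in $L^2(Z)$. So a subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $\xi\ne0$.

Fix a smooth section $v$ of $TM|_Z$, rescaled to have size $O(1)$. By Lemma~\ref{lem:slow} with $R$ of order $\eps^{-1}$,
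\[
o(\eps^{1-n})=\int_S\ip{L(v^\perp),\psi}=\int_Z\ip{v,\cL^*\xi_k}+O(\eps^{2-n}).
\]
Multiplying by $\eps^{n-1}$ and passing to the limit gives $\cL^*\xi=0$. In Case~B this is a contradiction. In Case~A, applying \eqref{eq:PL} to $\ip{\xi_k,h}\sigma$ shows that $\xi$ is orthogonal to each $h\in\cH$, which is again a contradiction.

So there is a unique $\psi$ orthogonal to $\cH$ with $LL^*\psi-e=h\in\cH$. Pairing with $\psi$ and using \eqref{eq:dual} gives the bound on $\cN(\psi)$. By (M1), $|L^*h|\lesssim\eps\sup|h|$. So pairing with $h$ gives
\[
\eps^{-n}\sup|h|^2\lesssim\|L^*\psi\|\,\|L^*h\|+\Bigl|\int_S\ip{e,h}\Bigr|\lesssim\eps^{1-n}\|e\|_\cD\sup|h| .
\]
Hence $\sup|h|\lesssim\eps\|e\|_\cD$, and so $\|h\|_\cD\lesssim\|e\|_\cD$.
\end{proof}

\subsection{Pointwise Estimates}\label{sec:pt}

Suppose that $V=L^*\psi$ and $LV=e$. For a parameter $\Lambda$, put
\[
H(z,R)=R^{-n}\int_{S\cap B_R}|V|^2+\inf_c\Bigl(R^{-n-2}\int_{S\cap B_R}|\psi-\pi c|^2+\Lambda\eps^2|c|^2\Bigr),
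\]
where $c$ runs over the sections of $\cE_0$ that are constant at $z$.

\begin{lemma}\label{lem:step}
There are $\theta\in(0,\frac1{20})$ and $\Lambda\ge\theta^{-1}$, independent of $k$, $z$ and $\psi$, such that
\[
H(z,\theta R)\le\theta^{-1/2}\max\{H(z,R),\Lambda\|e\|_\cD^2\}\qquad\text{for }\Lambda\le R\le(\Lambda\eps)^{-1}.
\]
\end{lemma}

\begin{proof}
Fix $\theta$. Consider any sequence of such data with $\Lambda\to\infty$, normalised so that the maximum on the right equals $1$. We show that a subsequence has $H(z,\theta R)\le C+o(1)$ with $C$ independent of $\theta$. Choosing $\theta^{-1/2}>C$ then proves the lemma by contradiction.

Along the sequence, $R\to\infty$, $\eps R\to0$ and $\|e\|_\cD\to0$. Let $c$ attain the infimum in $H(z,R)$, and put $\psi'=\psi-\pi c$. Then $\eps|c|\to0$. By ``mean square'' we mean $R^{-n}\int|\cdot|^2$ over $S\cap B_{3R/4}$. By (M1) and the bound on $\cK$, the difference $V-D^*\psi'$ tends to $0$ in mean square. By interior estimates for $DV=e-\cK V$, the sections $V$, $\nabla V$ and $\nabla^2V$ are bounded in mean square.

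Use normal coordinates $x$ and constant frames at $z$, and put $y=x/R$. After passing to a subsequence, the ambient tensors converge to constant ones and the principal part of $\cL^*$ converges to an operator $\cL_0^*$ with constant coefficients.

Apply Proposition~\ref{prop:korn} to $\chi\psi'$, where $\chi$ is a cut-off function equal to $1$ on $B_{R/2}$ and supported in $B_{3R/4}$. We obtain $\xi$ with
\begin{equation}\label{eq:xi}
\|\chi\psi'-\pi\xi\|+\bigl\|[\xi]\bigr\|_{L^2(Z)}\lesssim R^m .
\end{equation}
So $R^{-1}\xi(Ry)$ is bounded in $H^1$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a limit $\lambda$. We now find an equation for $\lambda$. All test objects below are smooth and compactly supported in $\{|y|<\frac14\}$.

\emph{Step 1.} There is a field $u\in L^2$, with values in $T_zM$, such that along a subsequence
\begin{equation}\label{eq:avg}
R^{-n}\int_SV\hk b(x/R)\longrightarrow\int\sigma\wedge(u\hk b)|_Z
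\end{equation}
for every test $(n-1)$-form $b$ with values in $\Lambda^{n-1}T_z^*M$.

Indeed, along a subsequence the left-hand side converges to a functional that is bounded in $L^2$. On forms $b$ along $Z$, every such functional has the stated shape for a unique tangential $u$, because $\sigma$ is non-degenerate. This settles Case~A.

In Case~B, terms containing $n_1^\flat\wedge n_2^\flat$ contribute nothing to either side. It remains to treat $b=n_i^\flat\wedge b'$ with $b'$ a $4$-form along $Z$. Then $(V\hk b)|_S=t\,b'|_S$, where $t=\ip{V,n_i}$. By (M3), $\Delta t\to0$ in mean square. Multiplying by $\chi^2t$ and integrating by parts gives $\|d(\chi t)\|=o(R^m)$. Let $U$ be the extension of $\chi t$ from Lemma~\ref{lem:ext}(i). By \eqref{eq:PL},
\[
\int_St\,b'(x/R)=\int_ZU\sigma\wedge b'(x/R)+o(R^n).
\]
So we take the $n_i$-component of $u$ to be a weak limit of $U(Ry)$.

\emph{Step 2.} Let $v$ be a test vector field. We have $\int\ip{V,v^\perp}=\int\ip{\psi',L(v^\perp)}+o(R^n)$, where $v$ is evaluated at $x/R$. By Lemma~\ref{lem:slow} and \eqref{eq:xi},
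\[
R^{-n}\int_S\ip{V,v^\perp}\longrightarrow\int\ip{v,\cL_0^*\lambda}.
\]
By \eqref{eq:cousin} and \eqref{eq:avg}, the same limit equals $\int\ip{Gu,v}$, where
\[
\ip{Gu,v}\vol_Z=\sigma\wedge\bigl(u\hk(v^\flat\wedge\Phi)\bigr)\big|_Z .
\]
Diagonalise $\sigma$ with respect to $\omega$, with eigenvalues $\sigma_j>0$ and complex coordinate hyperplanes $P_j$. Then $\ip{Gu,v}=\sum\sigma_j\ip{u^{\perp_j},v^{\perp_j}}$ by \eqref{eq:cousin}, where $\perp_j$ is the projection onto $P_j^\perp$. So $G$ is symmetric and positive definite, and $u=G^{-1}\cL_0^*\lambda$.

\emph{Step 3.} Let $\lambda'$ be a test section of $\cE_0$, and put $\xi'=R\lambda'(x/R)$. Then $\int\ip{LV,\xi'}=\int\ip{e,\xi'}=o(R^n)$. By \eqref{eq:lin} and \eqref{eq:avg}, this gives $\int\ip{u,\cL_0^*\lambda'}=0$. Hence
\[
\cL_0G^{-1}\cL_0^*\lambda=0\qquad\text{in }\{|y|<\tfrac14\}.
\]
This system has constant coefficients and is uniformly elliptic. So $|\lambda|+|\nabla\lambda|\le C$ on $\{|y|<\frac15\}$.

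\emph{Step 4.} Let $c'=R\lambda(0)$ and $\tilde\psi=\psi'-\pi c'$. By Step~3, \eqref{eq:xi} and the strong convergence,
\begin{equation}\label{eq:decay}
\int_{S\cap B_{2\theta R}}|\tilde\psi|^2\le(C+o(1))(\theta R)^{n+2}.
\end{equation}
Also $\Lambda\eps^2|c+c'|^2\le2+o(1)$, since $\Lambda\eps^2R^2\le\Lambda^{-1}$. This bounds the infimum in $H(z,\theta R)$.

Let $\chi_1$ be a cut-off function equal to $1$ on $B_{\theta R}$ and supported in $B_{2\theta R}$. Since $\eps|c'|\to0$, the difference $V-D^*\tilde\psi$ tends to $0$ in mean square. So
\[
\int\chi_1^2|V|^2=\int\ip{V,L^*(\chi_1^2\tilde\psi)}-\int\ip{V,[D^*,\chi_1^2]\tilde\psi}+o(R^n).
\]
The first term on the right is $\int\ip{e,\chi_1^2\tilde\psi}$, which is $o(R^n)$ by \eqref{eq:dual}. The second is at most $C(\theta R)^{-1}\|\chi_1V\|\,\|\tilde\psi\|_{L^2(S\cap B_{2\theta R})}$ in absolute value. By \eqref{eq:decay}, we get $\int\chi_1^2|V|^2\le(C+o(1))(\theta R)^n$.
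\end{proof}

\begin{proposition}\label{prop:inv}
The operator $\mathcal Ge=L^*\psi$, with $\psi$ as in Proposition~\ref{prop:L2}, satisfies $L\mathcal Ge-e\in\cH$ and
\[
\|\mathcal Ge\|_{C^{2,1/2}}\lesssim\eps^{-1/4}\|e\|_\cD .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:step} with $e+h$ in place of $e$. At $R=(\Lambda\eps)^{-1}$, taking $c=0$ and using Proposition~\ref{prop:L2} gives $H(z,R)\lesssim\|e\|_\cD^2$. Iterating until $R\in[\theta\Lambda,\Lambda]$ gives $\int_{S\cap B(z,1)}|V|^2\lesssim\eps^{-1/2}\|e\|_\cD^2$ for every $z$. The Schauder estimate for $DV=e+h-\cK V$ completes the proof.
\end{proof}

\subsection{Proof of the Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Consider the map $V\mapsto-\mathcal G(F(0)+Q(V))$. By Lemma~\ref{lem:map} and Proposition~\ref{prop:inv}, it preserves a ball of radius $C\eps^{3/4}$ in $C^{2,1/2}$ and has Lipschitz constant $O(\eps^{1/2})$ there. Its fixed point satisfies $F(V)=h$ for some $h\in\cH$. Let $X=\exp_V(S)$.

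In Case~B we have $h=0$ by assumption. In Case~A we use the idea behind semiregularity \cite{Blo72}. The form $h$ is closed, so $\int_Xh=\int_Z\sigma\wedge h=0$. On the other hand, $T(V)=h$ gives
\[
\int_Xh=\int_S\ip{h,h+\delta h(V)}=(1+o(1))\|h\|^2 .
\]
So $h=0$ here too. Hence $\tau|_X=0$, and $X$ is smooth by Elliptic Regularity. It is embedded and isotopic to $S$, since $V$ is small. It is connected by Lemma~\ref{lem:top}. The convergence of the currents follows from \eqref{eq:PL}, and the Euler characteristic is given by the adjunction formula.

By \eqref{eq:quad}, the operator $dQ_V\circ\mathcal G$ has norm $O(\eps^{1/2})$ with respect to $\|\cdot\|_\cD$. So $dF_V=L+dQ_V$ is surjective modulo $\cH$. As $T(V)=0$, equation \eqref{eq:perp} gives $dF_V=(1+KA)\,\pi\,dT_V$. The first factor is invertible. The second is the deformation operator of $X$, up to bundle isomorphisms. So this operator is surjective if $\cH=0$.

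In Case~A, the solutions $(V',h)$ of $F(V')=h$ near $(V,0)$ form a smooth manifold of dimension $\operatorname{ind}D+\dim\cH$. The argument above shows that $h=0$ on it. Finally, $\operatorname{ind}D=X\cdot X+c_1(Z)\cdot X$ by the Riemann--Roch Theorem.
\end{proof}

\begin{remark}\label{rem:real}
In Case~B, let $\iota$ be a free involution of $M$ that preserves $\Phi$ and $Z$ and satisfies $\iota^*\sigma=-\sigma$. Then $X_k$ can be chosen $\iota$-invariant for even $k$. Indeed, the tensor product of our line bundle with the pull-back of its conjugate has an antilinear lift of $\iota$. Donaldson's construction can be done with invariant sections \cite{Gay08}; since $\iota$ is free, this only requires adding to each peak section its disjointly supported image. After averaging $K$ over $\iota$, the maps $F$ and $\mathcal G$ are equivariant. So their fixed point $V$ is invariant.
\end{remark}

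\section{Examples}\label{sec:ex}

We first give a source of unobstructed polarised submanifolds and show that they survive perturbations. Then we prove Corollaries~\ref{cor:hol} and~\ref{cor:bdy}. In this section nothing is rescaled.

\subsection{Hypersurfaces in Calabi--Yau 4-Folds}

\begin{lemma}\label{lem:cy}
Let $Z$ be a closed, connected complex hypersurface in a Calabi--Yau $4$-fold $(M,\omega,\Omega)$, which need not be compact. Suppose that $h^{0,2}(Z)=0$ and that $\sigma=\omega|_Z$ has integral class. Then $(Z,\sigma)$ is unobstructed.
\end{lemma}

\begin{proof}
The bundle $\cE_0$ is the restriction of the orthogonal complement of $\omega$ in $\Lambda^2_7M$. This is associated with the $6$-dimensional real representation of $\mathrm{SU}(4)$. Every copy of that representation in $\Lambda^4$ consists of the forms $\omega\wedge(\mu+\bar\mu)$ with $\mu$ of type $(2,0)$ and $\omega^2\wedge\mu=a\,\Omega\wedge\bar\mu$, for some constant $a\ne0$. Write $\alpha_\xi$ in this way, and suppose that $\cL^*\xi=0$.

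Taking $v$ tangent to $Z$ gives $d\alpha_\xi|_Z=0$. So $\omega\wedge\partial\bar\mu|_Z=0$, that is, $\bar\mu|_Z$ is $\bar\partial^*$-closed. For normal $v$ we have $(v\hk\omega)|_Z=0$, and hence
\[
0=\bigl(v\hk d(\omega^2\wedge(\mu+\bar\mu))\bigr)\big|_Z=2\operatorname{Re}\bigl(a\,(v\hk\Omega)\wedge\bar\partial\bar\mu\bigr)\big|_Z .
\]
Using both $v$ and $Jv$, we see that $\bar\mu|_Z$ is $\bar\partial$-closed. So it is harmonic and therefore zero. Thus $\alpha_\xi|_Z=0$, and $\xi=0$ by \eqref{eq:alpha}.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $(Z,\sigma)$ be unobstructed in $(M,\Phi)$, and let $\Phi'$ be a $\Spin(7)$-structure that is $C^\infty$-close to $\Phi$ near $Z$. Then there is an embedding of $Z$, close to the inclusion, for which $(Z,\sigma)$ is polarised and unobstructed with respect to $\Phi'$.
\end{proposition}

\begin{proof}
Consider the $\cE_0$-component of $\sigma\wedge\exp_v^*\tau_{\Phi'}$, where $v=\cL^*\xi$. At $\Phi'=\Phi$ and $\xi=0$ it vanishes, and its linearisation is the invertible elliptic operator $\cL\cL^*$. The Implicit Function Theorem and Elliptic Regularity give a small smooth solution $\xi$.

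The restriction of $\tau_{\Phi'}$ to the new submanifold takes values in the corresponding bundle $\cE_0'$, which is close to $\cE_0$. So the whole form $\sigma\wedge\exp_v^*\tau_{\Phi'}$ vanishes. By \eqref{eq:alpha}, this says that $\sigma$ has type $(1,1)$. Positivity and unobstructedness are open conditions.
\end{proof}

\subsection{Holonomy Spin(7)}

\begin{proof}[Proof of Corollary~\ref{cor:hol}]
We use an example of Joyce \cite[Chapter~15]{Joy00}. Let
\[
Y=\{z_0^{12}+z_1^{12}+z_2^{12}+z_3^{12}+z_4^3+z_5^3=0\}\subseteq\mathbb{CP}^5_{1,1,1,1,4,4}.
\]
This Calabi--Yau orbifold has three singular points, given by $z_0=\dots=z_3=0$. They are exactly the fixed points of the involution
\[
\iota[z_0,\dots,z_5]=[\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar z_5,\bar z_4].
\]
The orbifold has an $\iota$-invariant torsion-free $\Spin(7)$-structure $\Phi$, coming from a Ricci-flat K\"ahler form $\omega$ in a multiple of the hyperplane class. Joyce resolves $Y/\iota$ to a compact manifold with torsion-free structures $\Phi_t$ of holonomy $\Spin(7)$. As $t\to0$, they converge uniformly to $\Phi$ on compact subsets of the smooth part of $Y/\iota$. The metrics are Ricci-flat. So by \cite{And90}, along a sequence $t\to0$ and after applying diffeomorphisms, the convergence there is smooth.

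The hypersurface $Z=Y\cap\{z_4=z_5\}$ is $\iota$-invariant and avoids the singular points. It is a smooth cyclic triple cover of $\mathbb{CP}^3$ branched along a surface of degree $12$. Hence
\[
H^2(Z,\mathcal O)=H^2\bigl(\mathbb{CP}^3,\mathcal O\oplus\mathcal O(-4)\oplus\mathcal O(-8)\bigr)=0 .
\]
Scale $\omega$ so that $\sigma=\omega|_Z$ has integral class. Then $(Z,\sigma)$ is unobstructed by Lemma~\ref{lem:cy}.

Fix one small $t$ in the sequence, and lift $\Phi_t$ to a neighbourhood of $Z$ in $Y$. Proposition~\ref{prop:stable} gives an unobstructed polarised submanifold for $\Phi_t$. It is $\iota$-invariant, by the uniqueness in the Implicit Function Theorem. Theorem~\ref{thm:B} and Remark~\ref{rem:real} now give invariant Cayley submanifolds $X_k$ for all large even $k$. The quotients $X_k/\iota$ are embedded in Joyce's manifold, and $\chi(X_k/\iota)\to\infty$. Their deformation operators are surjective by averaging over $\iota$.
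\end{proof}

\subsection{Cayley Submanifolds with Boundary}

\begin{lemma}\label{lem:rational}
Let $J$ be an almost complex structure on a closed $4$-manifold that is compatible with a symplectic form $\sigma$, and suppose that $\cH=0$. Then $J$ is compatible with an integral symplectic form.
\end{lemma}

\begin{proof}
The operator sending a $1$-form $\lambda$ to the anti-invariant part of $d\lambda$ has a bounded right inverse, since its adjoint has injective symbol and kernel $\cH=0$. So a closed form with rational class that is close to $\sigma$ can be made $J$-invariant by adding a small exact form. The result is still positive, and a multiple of it is integral.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bdy}]
The form $\sigma$ is closed \cite{McL98}. Together with the metric, it defines a compatible almost complex structure $J$ on $C_0$. The anti-invariant forms are the self-dual forms orthogonal to $\sigma$, so $\cH=0$. By Lemma~\ref{lem:rational} and Theorem~\ref{thm:A}, there are regular embedded $J$-holomorphic curves $\Sigma_g\subseteq C_0$ of arbitrarily large genus $g$.

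Leung, Wang and Zhu \cite{LWZ13} proved that for each regular $J$-holomorphic curve $\Sigma\subseteq C_0$ and all small $t>0$ there is an associative submanifold $A\cong[0,1]\times\Sigma$ with boundary on $C_0\cup C_t$. Then $S^1\times A$ is Cayley and meets $S^1\times(C_0\cup C_t)$ orthogonally \cite[Section~5.6]{Ohs14}.
\end{proof}

\end{document}
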